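\documentclass[journal,letterpaper,onecolumn]{IEEEtran}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{constr}{Construction}
\newtheorem{example}{Example}

\DeclareMathOperator{\ed}{ed}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bfa}{\boldsymbol a}
\newcommand{\bfb}{\boldsymbol b}
\newcommand{\bfu}{\boldsymbol u}
\newcommand{\bfv}{\boldsymbol v}
\newcommand{\bfw}{\boldsymbol w}
\newcommand{\bfx}{\boldsymbol x}
\newcommand{\bfy}{\boldsymbol y}
\newcommand{\bfz}{\boldsymbol z}

\begin{document}

\title{Length-Independent Protocols for Bounded Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties who share random bits can decide whether their strings are within Hamming distance $k$ by exchanging $O(k\log k)$ bits, however long the strings are. For edit distance, the cost of the known exact protocols grows with the length $n$, even when $k$ is a constant. We show that this growth is unnecessary. Our protocol computes the edit distance, or reports that it exceeds $k$, with $O(k\log k)$ bits for every length and every alphabet. This matches the lower bound inherited from Hamming distance, so the randomized communication complexity of the problem is $\Theta(k\log k)$ once $n\geq Ck^3$. The method resembles one used in coding for nanopore sequencing, where an error is first confined to a periodic stretch and then handled by a short check that is repeated along the word. We prove that the positions of isolated defects inside such a stretch do not affect the edit distance, so they need not be communicated. The same argument yields an exact edit-distance sketch of $k^{O(1)}$ bits, again independent of the length and the alphabet.
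\end{abstract}

\section{Introduction}\label{sec:intro}

Insertions, deletions and substitutions are the typical errors in DNA storage and in file synchronization. Many tasks in these areas begin by testing whether two long strings are within a few edits of each other. The reads of a sequencer, for example, are clustered in this way before decoding starts \cite{rashtchian}. If the strings are held by different parties, the natural cost of the test is the number of bits exchanged. For Hamming distance with threshold $k$, this cost is well understood. With shared randomness $O(k\log k)$ bits suffice \cite{huang}, and this is optimal for long strings \cite{saglam}. In particular, the cost does not depend on the length, which has made the problem a central example in the study of constant-cost communication \cite{hwz,fghh}.

Less is known for edit distance. For binary strings of length $n$, one party can recover a string within distance $k$ of its own from $O(k\log(n/k))$ bits \cite{orlitsky,haeupler}. To our knowledge, this is also the best known bound for merely testing the distance. Progress on deletion codes, such as \cite{engad}, concerns recovery, for which a factor $\log(n/k)$ is unavoidable. A separate line of work designs sketches, from which a third party computes the distance. Their size has been reduced from $O(k^8\log^5 n)$ \cite{bz} to $k^3\log^{O(1)}n$ \cite{jnw}, then to $k^2\log^{O(1)}n$ \cite{kps,bk}, and to $k\,2^{O(\sqrt{\log n\log\log n})}$ \cite{ks}. Sizes independent of $n$ are known for approximate tests, such as distinguishing distance $k$ from distance of order $k^2$ \cite{bjkk,cgk}. For the exact test, these works leave a gap between $\Omega(k\log k)$ and $O(k\log(n/k))$, which is unbounded for every fixed $k$.

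Periodic stretches play a role both here and in the work of Banerjee, Yehezkeally, Wachter-Zeh and Yaakobi on nanopore reads \cite{banerjee}. They show that the location of an error is ambiguous only along a periodic stretch of the stored word. A run-length constraint keeps these stretches short, and a short parity-check matrix, repeated along the word, then corrects the error at a cost that is logarithmic in the length of the stretch. Their converse, adapted from \cite{chrisnata}, uses cliques of the form $\{(ab)^h(ba)^{p-h}\}_h$. Any two members are equally close, and a decoder has to pay for naming $h$.

We also localize the errors and then repeat a short check, but we cannot constrain the inputs, so periodic stretches may be arbitrarily long. Since the distance between two members of such a clique does not depend on where their defects lie, a protocol that computes only the distance should not have to name these positions. Theorem~\ref{th:portrait} proves this for any number of defects of any shape.

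Formally, Alice holds $\bfx$, Bob holds $\bfy$, and they must output $\min\{\ed(\bfx,\bfy),k+1\}$, where $\ed$ is the edit distance. We prove that $O(k\log k)$ bits suffice for all lengths and alphabets, and that this is optimal for $n\geq Ck^3$ (Corollary~\ref{cor:main}). We also give sketches of $k^{O(1)}$ bits (Theorem~\ref{th:sketch}). For fixed $k$, both costs are constant.

Several tools are borrowed. The synchronizing walk is due to Chakraborty, Goldenberg and Kouck\'y \cite{cgk}, and was first used for exact sketches in \cite{bz}. Decompositions over which edit distance is additive were introduced by Bhattacharya and Kouck\'y \cite{bk}, with parameters that depend on $n$. Comparing a string with a purely periodic one, and shortening periodic stretches, are familiar from pattern matching and kernelization \cite{ckw,das}. Isolating differences by hashing into buckets is standard for Hamming distance \cite{huang,fghh}.

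Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:lower} derives the lower bound from \cite{saglam}. Section~\ref{sec:blocks} confines the edits to a few blocks that consist of few periodic pieces. Section~\ref{sec:simple} characterizes the distance between two such blocks. The protocol is assembled in Section~\ref{sec:protocol} and turned into a sketch in Section~\ref{sec:sketch}. Section~\ref{sec:concl} lists the questions that remain.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and Terminology}

Throughout, $k\geq2$, logarithms are binary, and all implicit constants are absolute. We write $[K]=\{1,\ldots,K\}$. A string $\bfx$ over a finite alphabet $\Sigma$ is indexed from $0$. We extend it to a sequence on $\Z$ by setting $x_i=\#$ for $i<0$ and for $i\geq|\bfx|$, where $\#\notin\Sigma$. The substring $x_a\cdots x_{b-1}$ is denoted by $\bfx[a,b)$.

The edit distance $\ed(\bfx,\bfy)$ is the least number of insertions, deletions and substitutions that turn $\bfx$ into $\bfy$, and
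\[
\ed_k(\bfx,\bfy)\triangleq\min\{\ed(\bfx,\bfy),k+1\}.
\]
We use four standard facts without comment. Edit distance is subadditive under concatenation. It is at least the difference of the lengths. It is unchanged when a common prefix or suffix is added or removed. It does not increase when all copies of $\#$ are erased from both strings.

The next definition involves an integer $P$ of order $k^4$, which is fixed in \eqref{eq:par1}.

\begin{defn}
A finite or infinite string $\bfw$ is \emph{smooth} if there is $p\in[P]$ such that $w_i=w_{i+p}$ whenever both symbols are defined. A finite string is \emph{$m$-simple} if it is a concatenation of at most $m$ smooth strings.
\end{defn}

Substrings of smooth strings are smooth, and so are all strings of length at most $P$. One edit turns an $m$-simple string into an $(m+2)$-simple string.

\begin{example}\label{eg:clique}
Let $\bfu=(01)^h(10)^{p-h}$ and $\bfv=(01)^{h'}(10)^{p-h'}$ with $h\neq h'$. Both are $2$-simple, for every $p$. They differ by the complementation of an alternating substring, so $\ed(\bfu,\bfv)=2$. The distance depends neither on $h$ and $h'$ nor on which of them is larger.
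\end{example}

\subsection{Properties of Periodic Strings and Alignments}

\begin{lemma}\label{lem:fw}
If two smooth strings, each indexed by an interval of $\Z$, agree on $2P$ consecutive positions, then they agree wherever both are defined, and their union is smooth. In particular, a smooth string of length at least $2P$ has a unique smooth extension to $\Z$.
\end{lemma}

\begin{IEEEproof}
Let $p,p'\leq P$ be periods of the two strings. By the theorem of Fine and Wilf \cite{finewilf}, a string of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$. This applies to the common part. The common part contains a full period of each string, so both strings have period $\gcd(p,p')$.
\end{IEEEproof}

\begin{lemma}\label{lem:align}
Let $d=\ed(\bfx,\bfy)$. There are a multiset $E$ of $d$ \emph{sites} in $\{0,\ldots,|\bfx|\}$ and a map $\delta:\Z\setminus E\to\{-d,\ldots,d\}$ with the following properties.
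\begin{enumerate}
\item For all $i\notin E$ we have $x_i=y_{i+\delta(i)}$. The map $\delta$ is constant on every interval that avoids $E$. It equals $0$ for $i<0$ and $|\bfy|-|\bfx|$ for $i>|\bfx|$.
\item For $a<b$ outside $E$, the distance between $\bfx[a,b)$ and $\bfy[a+\delta(a),b+\delta(b))$ is at most the number of sites in $[a,b)$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Fix an optimal alignment, and extend it by matching the copies of $\#$ on either side. The site of a substitution or deletion is the affected position of $\bfx$. The site of an insertion is the position of the next symbol of $\bfx$. Every position $i$ that is not a site is matched to a position $i+\delta(i)$ of $\bfy$, and $\delta$ can change only across a site. The second property follows by restricting the alignment.
\end{IEEEproof}

\subsection{Communication Model}

The parties share an unlimited supply of random bits and have unlimited computing power. The cost of a protocol is the worst-case number of bits exchanged. Let $R_\Sigma(n,k)$ be the least cost of a protocol that outputs $\ed_k(\bfx,\bfy)$ with probability at least $2/3$ for all strings $\bfx,\bfy$ of length at most $n$ over $\Sigma$. In a \emph{sketching scheme}, each party sends a single message to a referee, who sees the shared randomness and produces the output. All random functions below are uniformly distributed, mutually independent, and part of the shared randomness.

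\section{Minimum Communication for Bounded Edit Distance}\label{sec:lower}

The lower bound is a short consequence of the following result.

\begin{theorem}[Sa\u{g}lam \cite{saglam}]\label{th:saglam}
There is a constant $C'$ such that for $r\geq C'k^2$, deciding with error at most $1/3$ whether two $r$-bit strings have Hamming distance at most $k$ requires $\Omega(k\log k)$ bits, even with shared randomness.
\end{theorem}

\begin{theorem}\label{th:lower}
There is a constant $C$ such that $R_\Sigma(n,k)=\Omega(k\log k)$ whenever $|\Sigma|\geq2$ and $n\geq Ck^3$.
\end{theorem}

\begin{IEEEproof}
Encode an $r$-bit string $\bfa$ as the concatenation $f(\bfa)$ of the \emph{units} $10^ka_i$. Clearly $\ed(f(\bfa),f(\bfb))\leq d_H(\bfa,\bfb)$, where $d_H$ is the Hamming distance. Suppose that $\ed(f(\bfa),f(\bfb))\leq k$, and apply Lemma~\ref{lem:align}.

If a unit of $f(\bfa)$ contains no site, then $\delta$ is constant on it. A nonzero value would give two occurrences of $10^k$ in $f(\bfb)$ at distance at most $k$, which is impossible. So the value is $0$, and $a_i=b_i$. Hence every unit with $a_i\neq b_i$ contains a site, and $d_H(\bfa,\bfb)\leq k$.

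The two distances are therefore at most $k$ for exactly the same pairs. Since $f(\bfa)$ has length $r(k+2)$, Theorem~\ref{th:saglam} applies.
\end{IEEEproof}

\section{Localization of the Edits}\label{sec:blocks}

In this section each party cuts its own string into blocks, without communication. If the strings are close, then corresponding blocks receive the same index, and the few blocks that differ are simple.

\subsection{A Synchronizing Walk}

For every $t\geq0$, let $h_t:(\Sigma\cup\{\#\})^2\to\{1,2\}$ be a random function.

\begin{defn}
The \emph{walks} of $\bfx$ and $\bfy$ start at $i_0=j_0=0$ and continue by
\[
i_{t+1}=i_t+h_t(x_{i_t},x_{i_t+1}),\qquad j_{t+1}=j_t+h_t(y_{j_t},y_{j_t+1}).
\]
A time $t$ is a \emph{mismatch} if $(x_{i_t},x_{i_t+1})\neq(y_{j_t},y_{j_t+1})$.
\end{defn}

The difference $j_t-i_t$ changes only at mismatches, and then by at most one. The following is a weak form of the main estimate of \cite{cgk}. Our walk differs slightly from theirs, so a proof is given in the appendix.

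\begin{lemma}\label{lem:walk}
There is an integer constant $C_0$ such that if $\ed(\bfx,\bfy)\leq k$, then with probability at least $0.99$ there are at most $C_0k^4$ mismatches.
\end{lemma}

We now fix
\begin{equation}\label{eq:par1}
T=C_0k^4,\quad P=T+k,\quad L=2P+1,\quad \theta=\frac1{100LP},\quad N=\frac{200k}{\theta},\quad m=4N+2k+1.
\end{equation}
None of these depends on the lengths of the strings or on $\Sigma$.

\subsection{Decomposition into Blocks}

Every time $t\geq1$ is \emph{marked} with probability $\theta$, independently of all else. The marks are part of the shared randomness.

\begin{defn}\label{def:blocks}
A time $t$ is \emph{rough} for $\bfx$ if $\bfx[i_t,i_{t+L})$ is not smooth. The \emph{cut times} of $\bfx$ are $0$ and all marked rough times. The \emph{block} $\bfx^{(t)}$ at a cut time $t$ is $\bfx[i_t,i_{t'})$, where $t'$ is the next cut time, or $\bfx[i_t,|\bfx|)$ if there is none. The pairs $(t,\bfx^{(t)})$ are called \emph{items}, and $\cS(\bfx)$ is the set of all items of $\bfx$.
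\end{defn}

A rough time satisfies $i_t<|\bfx|$. Thus $\bfx$ is the concatenation of its finitely many blocks in order of time.

\begin{theorem}\label{th:decomp}
If $\ed(\bfx,\bfy)\leq k$, then the following hold together with probability at least $0.97$.
\begin{enumerate}
\item The strings $\bfx$ and $\bfy$ have the same cut times.
\item $\sum_t\ed(\bfx^{(t)},\bfy^{(t)})=\ed(\bfx,\bfy)$.
\item Whenever $\bfx^{(t)}\neq\bfy^{(t)}$, both blocks are $m$-simple.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Take $E$ and $\delta$ from Lemma~\ref{lem:align}, and fix walks with at most $T$ mismatches. Then $|j_t-i_t|\leq T$ for all $t$. Call a time $t$ \emph{clean} if $[t,t+L)$ contains no mismatch and $[i_t,i_{t+L})$ contains no site. Each mismatch and each site spoils at most $L$ times, so at most $LP$ times are not clean. With probability at least $0.99$ none of them is marked, and we assume this.

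At a clean time $t$ the two walks read the same symbols for $L$ steps, so $\bfx[i_t,i_{t+L})=\bfy[j_t,j_{t+L})$. Hence $t$ is rough for both strings or for neither, which proves the first claim.

The same string $\bfx[i_t,i_{t+L})$ also occurs in $\bfy$ at position $i_t+\delta(i_t)$. If this position differs from $j_t$, the string has period $|j_t-i_t-\delta(i_t)|\leq T+k=P$, and $t$ is not rough. Therefore $j_t=i_t+\delta(i_t)$ at every cut time $t\geq1$. By Lemma~\ref{lem:align}, $\ed(\bfx^{(t)},\bfy^{(t)})$ is at most the number of sites in the block $\bfx^{(t)}$, where a site at $|\bfx|$ is assigned to the last block. Together with subadditivity, this proves the second claim.

For a site $e$, let $s$ be the time with $e\in[i_s,i_{s+1})$. If more than $N$ times up to $s$ are rough for $\bfx$, the last $N$ of them are all unmarked with probability $(1-\theta)^N\leq1/(\theta N)=1/(200k)$. The same holds for the first $N$ rough times after $s$. So with probability at least $0.99$, every block of $\bfx$ that contains a site spans at most $2N$ rough times.

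Such a block is a concatenation of steps $\bfx[i_s,i_{s+1})$, the last block being truncated at $|\bfx|$. A step at a rough time has length at most $2$ and is smooth. The windows $\bfx[i_s,i_{s+L})$ of consecutive times overlap in at least $2P$ positions. By Lemma~\ref{lem:fw}, the steps of a maximal run of times that are not rough therefore form one smooth string. The block is thus $(4N+1)$-simple. Its partner is within $k$ edits of it, so both are $m$-simple.
\end{IEEEproof}

\section{Edit Distance between Simple Strings}\label{sec:simple}

An $m$-simple string may be arbitrarily long, and the positions at which its pieces meet are too costly to send. We now define a short summary that omits them. Set
\begin{equation}\label{eq:par2}
W=P+k,\qquad \Lambda=1000k(2m+k+2)W,\qquad K=1000k(2mP)^2 .
\end{equation}
In this section all strings are over the alphabet $[K]$. Choose $\omega$ uniformly from $\{0,\ldots,\Lambda-1\}$ and a random function $\eta:\Z\to[K]$.

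\begin{defn}\label{def:portrait}
The \emph{grid points} are $g_c=\omega+c\Lambda$ for $c\in\Z$. \emph{Cell} $c$ is the interval $[g_c,g_{c+1})$, and its \emph{frame} in $\bfu$ is the string $\bfu[g_c-W,g_{c+1}+W)$. The cell is \emph{active} for $\bfu$ if this frame is not smooth. The \emph{portrait} $\pi(\bfu)$ is the list, in increasing order of $c$, of the pairs
\[
\big(\eta(c),\ \bfu[g_c-W,g_{c+1}+W)\big)
\]
for the cells $c$ that are active for $\bfu$.
\end{defn}

The extension of an $m$-simple string to $\Z$ consists of smooth pieces that meet at no more than $m+1$ \emph{joints}. Every active frame contains a joint, and a joint lies in at most two frames. So the portrait has at most $2(m+1)$ entries and can be written with $k^{O(1)}$ bits.

\subsection{Characterization of the Distance}

Fix $m$-simple strings $\bfu$ and $\bfv$. If $\ed(\bfu,\bfv)\leq k$, fix also $E$ and $\delta$ as in Lemma~\ref{lem:align}. We call $(\omega,\eta)$ \emph{good} if the following hold.
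\begin{enumerate}
\item[(G1)] The map $\eta$ is injective on the set of cells that are active for $\bfu$ or for $\bfv$.
\item[(G2)] No joint of $\bfu$ or $\bfv$ is within distance $W$ of a grid point.
\item[(G3)] If $\ed(\bfu,\bfv)\leq k$, then no site is within distance $W$ of a grid point.
\end{enumerate}
Conditions (G2) and (G3) concern at most $2m+k+2$ positions, each of which violates them with probability at most $3W/\Lambda$. Condition (G1) fails with probability at most $(4m+4)^2/(2K)$. Hence $(\omega,\eta)$ is good with probability at least $1-1/(200k)$. We assume in this subsection that it is good.

A cell is \emph{shared} if it is active for both strings, \emph{private} if it is active for exactly one, and \emph{idle} otherwise.

\begin{defn}
An integer $s$ \emph{fits} at a grid point $g$ if $|s|\leq k$ and $\bfu[g-P,g+P)=\bfv[g+s-P,g+s+P)$. For a cell $c$, let
\[
\psi_c(s,s')\triangleq\ed\big(\bfu[g_c,g_{c+1}),\,\bfv[g_c+s,g_{c+1}+s')\big)
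\]
if $|s|\leq k$ and $s'$ fits at $g_{c+1}$, and let $\psi_c(s,s')=\infty$ otherwise. A \emph{chain} is an integer sequence $(s_c)_{c\in\Z}$ that is $0$ for all sufficiently small $c$ and constant for all sufficiently large $c$. Its \emph{cost} is $\sum_c\psi_c(s_c,s_{c+1})$.
\end{defn}

Note that $\psi_c(s,s')\geq|s'-s|$. Lemma~\ref{lem:fw} has two further consequences. First, both strings are smooth on $[g-W,g+W)$ by (G2), so if $s$ fits at $g$, then
\begin{equation}\label{eq:fit}
u_i=v_{i+s}\quad\text{whenever } i,\,i+s\in[g-W,g+W).
\end{equation}
Second, if $c$ is idle and $s$ fits at $g_c$, then $s$ fits at $g_{c+1}$ and $\psi_c(s,s)=0$.

\begin{lemma}\label{lem:chain}
Every chain has cost at least $\ed(\bfu,\bfv)$. If $\ed(\bfu,\bfv)\leq k$, then equality holds for a chain with $s_{c+1}=s_c$ at every idle cell $c$.
\end{lemma}

\begin{IEEEproof}
The first statement follows by concatenating the cells and erasing all copies of $\#$. If $\ed(\bfu,\bfv)\leq k$, put $s_c=\delta(g_c)$. By (G3) and Lemma~\ref{lem:align}, each $s_c$ fits at $g_c$, and the cost is at most $\ed(\bfu,\bfv)$.

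Now consider a maximal run of idle cells, with value $s$ at its left end and $s'$ at its right end. For the two infinite runs, use the limiting values of the chain. Replace all values along the run by $s$, which fits throughout the run. The terms of the run summed to at least $|s'-s|$ and now vanish. The term of the following cell, if there is one, grows by at most $|s'-s|$, because one endpoint of its substring of $\bfv$ moves by that amount. So the cost does not increase.
\end{IEEEproof}

The next lemma shows that a private cell is sensitive only to the change of the shift across it.

\begin{lemma}\label{lem:private}
Let $c$ be a private cell. There is a function $\varphi_c:\Z\to\Z_{\geq0}\cup\{\infty\}$ with $\varphi_c(\Delta)\geq|\Delta|$ such that
\[
\psi_c(s,s')=\varphi_c(s'-s)\quad\text{whenever $s$ fits at $g_c$ and $|s'|\leq k$.}
\]
The function $\varphi_c$ is determined by which string is active at $c$ and by the frame of $c$ in that string.
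\end{lemma}

\begin{IEEEproof}
Write $g=g_c$ and $g'=g_{c+1}$. Suppose first that $c$ is active for $\bfu$. Let $\bfz$ be the smooth extension of $\bfu[g-P,g+P)$ to $\Z$. Define
\[
\varphi_c(\Delta)=\ed\big(\bfu[g,g'),\,\bfz[g,g'+\Delta)\big)
\]
if $|\Delta|\leq2k$ and $\bfu[g'-P,g'+P)=\bfz[g'+\Delta-P,g'+\Delta+P)$, and $\varphi_c(\Delta)=\infty$ otherwise. This depends only on the frame of $c$ in $\bfu$.

The frame of $c$ in $\bfv$ is smooth. If $s$ fits at $g$, Lemma~\ref{lem:fw} therefore gives $v_{i+s}=z_i$ whenever $i+s\in[g-W,g'+W)$. Substituting this into the definition of $\psi_c(s,s')$ gives $\varphi_c(s'-s)$.

Suppose now that $c$ is active for $\bfv$. By \eqref{eq:fit}, $s$ fits at a grid point for the pair $(\bfu,\bfv)$ if and only if $-s$ fits there for the pair $(\bfv,\bfu)$. If $s$ fits at $g$ and $s'$ fits at $g'$, then \eqref{eq:fit} also gives
\[
\ed\big(\bfu[g,g'),\bfv[g+s,g'+s')\big)=\ed\big(\bfu[g-s,g'-s'),\bfv[g,g')\big),
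\]
since the two sides differ by adding or removing a common prefix and a common suffix. So the first case applies with the strings exchanged and $\Delta$ replaced by $-\Delta$.
\end{IEEEproof}

\begin{example}
Let $\bfu$ and $\bfv$ be long all-zero strings of equal length, except for a single $1$ in each. Suppose that the two ones lie in different cells, far from the ends. Both cells are private. For $|\Delta|\leq2k$, the cell of $\bfu$ has $\varphi(\Delta)=1+\Delta$ if $\Delta\geq0$ and $\varphi(\Delta)=|\Delta|$ if $\Delta<0$. The cell of $\bfv$ has the mirror image of this function. Together they cost at least $2$, and they cost exactly $2$ with no net change of shift, whichever comes first.
\end{example}

Portraits do not reveal how the private cells of $\bfu$ interleave with those of $\bfv$. Lemma~\ref{lem:private} makes this harmless.

\begin{theorem}\label{th:portrait}
There is a function $\Phi$, depending only on $k$ and taking values in $\{0,\ldots,k+1\}$, such that for all $m$-simple strings $\bfu,\bfv$ over $[K]$,
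\[
\Pr_{\omega,\eta}\big[\Phi(\pi(\bfu),\pi(\bfv))=\ed_k(\bfu,\bfv)\big]\geq1-\frac1{200k}.
\]
\end{theorem}

\begin{IEEEproof}
Let $(\omega,\eta)$ be good, and let $c_1<\cdots<c_r$ be the cells that are not idle. For $\Delta_1,\ldots,\Delta_r\in\Z$, put $\sigma_j=\Delta_1+\cdots+\Delta_j$ and $\sigma_0=0$. Define
\begin{equation}\label{eq:F}
F\triangleq\min_{\Delta_1,\ldots,\Delta_r}\Bigg(\sum_{j:\,c_j\text{ private}}\varphi_{c_j}(\Delta_j)+\sum_{j:\,c_j\text{ shared}}\psi_{c_j}(\sigma_{j-1},\sigma_j)\Bigg).
\end{equation}

We claim that $\min\{F,k+1\}=\ed_k(\bfu,\bfv)$. If $\ed(\bfu,\bfv)\leq k$, the increments of the chain in Lemma~\ref{lem:chain} show, by Lemma~\ref{lem:private}, that $F\leq\ed(\bfu,\bfv)$.

Conversely, suppose that some increments give a total of at most $k$ in \eqref{eq:F}. The $j$-th term is at least $|\Delta_j|$, so $|\sigma_j|\leq k$ for all $j$. The value $0$ fits at all grid points far to the left, and a fitting value continues to fit across idle cells. We argue by induction on $j$. If $\sigma_{j-1}$ fits at the left end of $c_j$, then the $j$-th term equals $\psi_{c_j}(\sigma_{j-1},\sigma_j)$, by Lemma~\ref{lem:private} when $c_j$ is private. This term is finite, so $\sigma_j$ fits at the right end of $c_j$. We obtain a chain whose cost is the given total. By Lemma~\ref{lem:chain}, $\ed(\bfu,\bfv)\leq F$, and the claim follows.

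It remains to compute $F$ from the portraits. By (G1), the shared cells are those whose labels occur in both lists. The portraits thus give the shared cells in order, and for each private cell the number of shared cells that precede it. They also determine $\varphi_c$ for each private cell and $\psi_c$ for each shared cell.

Now permute the private cells between two consecutive shared cells, or before the first, or after the last, and permute their increments in the same way. The first sum in \eqref{eq:F} is unchanged. So are the partial sums on both sides of each shared cell, and hence the second sum. Therefore $F$ has the same value for every order that is consistent with the two portraits. Let $\Phi$ be $\min\{F,k+1\}$, evaluated for any such order. On pairs of lists for which this recipe is undefined, let $\Phi=k+1$.
\end{IEEEproof}

\subsection{An Upper Bound on the Number of Portraits}

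A portrait is too long for the optimal protocol. It can be replaced by a short hash, because few portraits are compatible with the other party's string. For $1\leq d\leq k$, let
\[
\cL_d(\bfv)\triangleq\{\pi(\bfu):\bfu\text{ is a string over }[K]\text{ with }\ed(\bfu,\bfv)\leq d\}.
\]

\begin{lemma}\label{lem:count}
There is a constant $C_1$ such that $|\cL_d(\bfv)|\leq k^{C_1d}$ for all $\omega$ and $\eta$, all $m$-simple $\bfv$ and all $1\leq d\leq k$.
\end{lemma}

\begin{IEEEproof}
For $0\leq j\leq k$, define $\pi_j$ as in Definition~\ref{def:portrait}, with $W+j$ in place of $W$. We speak of $j$-frames accordingly. Every position lies in one or two $j$-frames. Let $\bfw$ be $(m+2k)$-simple, so that $\pi_j(\bfw)$ has at most $2(m+2k+1)$ entries, and let $j\geq1$. We show that, given $\pi_j(\bfw)$, there are only $k^{O(1)}$ possibilities for $\pi_{j-1}(\bfw')$ as $\bfw'$ ranges over the strings with $\ed(\bfw,\bfw')\leq1$. Applying this $d$ times, starting from $\pi_d(\bfv)$, proves the lemma.

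If $\bfw'=\bfw$, there is one possibility. Otherwise, let the edit substitute or delete $w_e$, or insert a symbol before it. If the $j$-frame of a cell does not contain position $e$, then its $(j-1)$-frame in $\bfw'$ is a substring of its $j$-frame in $\bfw$. The offset of this substring depends only on the type of the edit and on the side on which $e$ lies. In particular, such a cell can be listed in $\pi_{j-1}(\bfw')$ only if it is listed in $\pi_j(\bfw)$. Hence $\pi_{j-1}(\bfw')$ is determined by $\pi_j(\bfw)$ and the following data:
\begin{enumerate}
\item the type of the edit and the new symbol, if any;
\item the numbers of listed $j$-frames that lie entirely before $e$ and entirely after $e$;
\item for each of the at most two cells $c$ whose $j$-frame contains $e$, the label $\eta(c)$, the offset of $e$ in the frame, and the content of the frame in $\bfw$.
\end{enumerate}

Apart from the contents, these data clearly take $k^{O(1)}$ values. If $c$ is listed, its content is one of the entries of $\pi_j(\bfw)$. If it is not, consider the nearest listed cell to its left. The frames after that cell, up to and including the frame of $c$, are smooth, and consecutive frames overlap in at least $2P$ positions. By Lemma~\ref{lem:fw}, the content is a substring of the smooth extension of the last $2P$ symbols of that listed frame. This leaves at most $P$ choices for each listed frame. If no cell to the left is listed, the same argument shows that the content consists of copies of $\#$.
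\end{IEEEproof}

\section{An Optimal Protocol}\label{sec:protocol}

One obstacle remains. The parties cannot afford to find out \emph{which} of their blocks differ, since naming one block may take $\log n$ bits. They apply the same short check to all blocks instead, and add up the results so that the common blocks cancel.

Let $\mathcal D$ be the symmetric difference of $\cS(\bfx)$ and $\cS(\bfy)$. Put $B=10^4k^2$ and $\ell=\lceil\log(10^4k)\rceil$. A random function assigns to every possible item a \emph{bucket} in $[B]$. A second one assigns to it a \emph{fingerprint} in $\{0,1\}^\ell$. Let $\bfa(\bfx)$ be the vector of length $B$ whose $b$-th entry is the bitwise sum modulo $2$ of the fingerprints of the items of $\bfx$ in bucket $b$.

\begin{lemma}\label{lem:buckets}
The following holds with probability at least $0.999$. If $|\mathcal D|>2k$, then $\bfa(\bfx)$ and $\bfa(\bfy)$ differ in more than $2k$ entries. If $|\mathcal D|\leq2k$, then the items of $\mathcal D$ lie in distinct buckets, and these are exactly the entries in which the two vectors differ.
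\end{lemma}

\begin{IEEEproof}
Fix $\min\{|\mathcal D|,2k+1\}$ items of $\mathcal D$. Two of them share a bucket with probability at most $(2k+1)^2/(2B)$. In a bucket that meets $\mathcal D$, the two entries coincide with probability $2^{-\ell}$. In any other bucket they coincide always. Finally, $(2k+1)^2/(2B)+(2k+1)2^{-\ell}<0.001$.
\end{IEEEproof}

Suppose that a bucket contains exactly one item of $\mathcal D$, and let $f$ be a function from items to $r$-bit strings that both parties know. If each party sends the sum modulo $2$ of $f$ over its own items in the bucket, then the sum of the two messages is the value of $f$ at that item. We call this a \emph{query}. It costs $2r$ bits, and $f$ may depend on all earlier messages. Similarly, by exchanging the numbers of their items in the bucket modulo $3$, the parties learn who owns the item.

The protocol also uses $\omega$ and $\eta$ from Section~\ref{sec:simple}, a random function $\tau$ from times to $[B]$, and a random function $\lambda:\Sigma\to[K]$, which is applied to strings symbol by symbol. An $m$-simple string remains $m$-simple under $\lambda$. Functions of $m$-simple blocks are taken to be zero on all other blocks.

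\begin{constr}\label{con:protocol}
Alice and Bob compute $\cS(\bfx)$ and $\cS(\bfy)$, and proceed as follows.
\begin{enumerate}
\item Alice sends a random hash of $\bfa(\bfx)$ with $\lceil2k\log(B2^\ell+1)\rceil+10$ bits. Bob looks for a vector with this hash that differs from $\bfa(\bfy)$ in at most $2k$ entries. If there is none, the output is $k+1$. Otherwise, he announces the buckets in which the first such vector differs from $\bfa(\bfy)$.

\item For the item $(t,\bfw)$ in each announced bucket, the parties learn its owner, query whether $\bfw$ is $m$-simple, and query $\tau(t)$. They output $k+1$ unless all these blocks are $m$-simple and every value of $\tau$ that occurs does so exactly once for each owner. The items are then matched in pairs $(t,\bfu)$, $(t',\bfv)$ with $\tau(t)=\tau(t')$, where $\bfu$ belongs to Alice and $\bfv$ to Bob.

\item For $d=1,2,4,\ldots$, every pair that has no value yet is given a \emph{trial} of weight $d$. The parties first query a fresh random hash of $\pi(\lambda(\bfu))$ with $\lceil C_1d\log k\rceil+\ell$ bits. They then query the following function of $\bfv$. If $\cL_{\min\{d,k\}}(\lambda(\bfv))$ contains a portrait with the announced hash, it returns $\Phi(\pi^*,\pi(\lambda(\bfv)))$, where $\pi^*$ is the first such portrait. This becomes the value of the pair. Otherwise it returns a failure symbol. If a trial would raise the total weight of all trials above $4k$, the parties stop and output $k+1$.

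\item The output is the sum of the values of the pairs, or $k+1$ if this sum exceeds $k$.
\end{enumerate}
\end{constr}

\begin{lemma}\label{lem:cost}
Construction~\ref{con:protocol} exchanges $O(k\log k)$ bits on every input.
\end{lemma}

\begin{IEEEproof}
Since $\log B$ and $\ell$ are $O(\log k)$, the first step costs $O(k\log k)$ bits. The second step costs $O(\log k)$ bits for each of at most $2k$ buckets. A trial of weight $d$ costs $O(d\log k)$ bits, and the total weight is at most $4k$.
\end{IEEEproof}

\begin{theorem}\label{th:protocol}
For all strings $\bfx,\bfy$ over any finite alphabet, Construction~\ref{con:protocol} outputs $\ed_k(\bfx,\bfy)$ with probability at least $0.9$.
\end{theorem}

\begin{IEEEproof}
Fix the walks and the marks, and hence $\mathcal D$. The remaining randomness is independent of them. We exclude the following failures.
\begin{itemize}
\item The conclusion of Lemma~\ref{lem:buckets} fails. This has probability at most $0.001$.
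\item In the first step, a vector other than $\bfa(\bfx)$ has the announced hash and is within $2k$ entries of $\bfa(\bfy)$. There are at most $(B2^\ell+1)^{2k}$ candidates, so this has probability at most $2^{-10}$.
\item We have $|\mathcal D|\leq2k$, and $\tau$ is not injective on the times that occur in $\mathcal D$. This has probability at most $0.001$.
\item For one of the at most $k$ pairs, $\lambda$ is not injective on the symbols of $\bfu$ and $\bfv$, or $\Phi(\pi(\lambda(\bfu)),\pi(\lambda(\bfv)))\neq\ed_k(\lambda(\bfu),\lambda(\bfv))$. Two $m$-simple strings contain at most $2mP$ distinct symbols. By \eqref{eq:par2} and Theorem~\ref{th:portrait}, this has probability at most $0.01$ in total.
\item In some trial, a listed portrait other than $\pi(\lambda(\bfu))$ has the announced hash. By Lemma~\ref{lem:count}, this has probability at most $4k2^{-\ell}<0.001$.
\end{itemize}
Their total probability is below $0.02$. In their absence, the first step either detects that $|\mathcal D|>2k$ or announces exactly the buckets of $\mathcal D$. All queries are then answered correctly, matched items have equal times, and every value obtained in the third step equals $\ed_k(\bfu,\bfv)$.

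Suppose that $\ed(\bfx,\bfy)>k$. If the protocol passes the second step, then the two strings have the same cut times, and their blocks are equal outside the pairs. By subadditivity, the distances of the pairs sum to more than $k$. So the output is $k+1$, whether or not the protocol stops early.

Suppose that $\ed(\bfx,\bfy)\leq k$. With probability at least $0.97$, the conclusions of Theorem~\ref{th:decomp} hold. Then $\mathcal D$ consists of at most $k$ pairs of $m$-simple blocks, whose distances $d_1,d_2,\ldots$ are positive and sum to $\ed(\bfx,\bfy)$. So the protocol passes the first two steps. The $i$-th pair receives its value no later than in the first trial of weight $d\geq d_i$. Its trials therefore have total weight less than $4d_i$, and the protocol does not stop early. The output is $\sum_id_i=\ed(\bfx,\bfy)$.
\end{IEEEproof}

Theorem~\ref{th:lower}, Lemma~\ref{lem:cost} and Theorem~\ref{th:protocol} combine to give the main result.

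\begin{corollary}\label{cor:main}
For all $k\geq2$, all $n$ and all finite alphabets $\Sigma$, we have $R_\Sigma(n,k)=O(k\log k)$. If $|\Sigma|\geq2$ and $n\geq Ck^3$, then
\[
R_\Sigma(n,k)=\Theta(k\log k).
\]
The same bounds hold for deciding whether $\ed(\bfx,\bfy)\leq k$.
\end{corollary}

\section{Sketches of Length-Independent Size}\label{sec:sketch}

Construction~\ref{con:protocol} uses interaction only to select buckets and to shorten portraits. Both can be dropped at a polynomial cost in $k$.

\begin{theorem}\label{th:sketch}
There is a sketching scheme with messages of $k^{O(1)}$ bits that outputs $\ed_k(\bfx,\bfy)$ with probability at least $0.9$, for strings of all lengths over any finite alphabet.
\end{theorem}

\begin{IEEEproof}
For an item $(t,\bfw)$, let $f(t,\bfw)$ consist of $\tau(t)$, a bit stating whether $\bfw$ is $m$-simple, and, if it is, the portrait $\pi(\lambda(\bfw))$. This fits into a fixed length of $k^{O(1)}$ bits. Alice sends $\bfa(\bfx)$. For each of the $B$ buckets, she also sends the number of her items in it modulo $3$ and the sum modulo $2$ of $f$ over these items. Bob does the same for $\bfy$.

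The referee outputs $k+1$ if $\bfa(\bfx)$ and $\bfa(\bfy)$ differ in more than $2k$ entries. Otherwise, by Lemma~\ref{lem:buckets}, the messages reveal the owner and the value of $f$ for every item of $\mathcal D$. The referee carries out the second step of Construction~\ref{con:protocol}, gives each pair the value $\Phi(\pi(\lambda(\bfu)),\pi(\lambda(\bfv)))$, and carries out the fourth step. The proof of Theorem~\ref{th:protocol} applies, with the second and fifth failures omitted.
\end{IEEEproof}

\section{Conclusion}\label{sec:concl}

We have determined the randomized communication complexity of bounded edit distance for long strings, and found it to be of the same order as for Hamming distance. The edits can be confined to a few blocks made of periodic pieces, and a short check summed over all blocks gives access to those that differ. Within a block, the positions of isolated defects carry information that a decoder would need but that does not affect the distance. Omitting them removes the dependence on the length.

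Several questions remain. The exponent in Theorem~\ref{th:sketch} is large and has not been optimized, so the sketches of \cite{bk,ks} are shorter unless $n$ is very large compared with $k$. We do not know whether $O(k\log k)$ bits can be achieved without interaction. The third step of our protocol searches a list of size $k^{O(k)}$, and we have not addressed running time. Finally, our lower bound does not cover lengths below $Ck^3$.

\appendix[Proof of Lemma~\ref{lem:walk}]

\begin{IEEEproof}
The argument follows \cite{cgk}. At a mismatch, the two walks evaluate the fresh function $h_t$ at different points. So $j_t-i_t$ changes by $-1$, $0$ or $1$ with probabilities $1/4$, $1/2$ and $1/4$, independently of the past. Number the mismatches $0,1,2,\ldots$, and let $S_r$ be the value of $j_t-i_t$ at mismatch $r$. After the last mismatch, continue with independent steps. Then $S_0=0,S_1,S_2,\ldots$ is a lazy simple random walk.

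Take $E$ and $\delta$ from Lemma~\ref{lem:align}. Call a position $i$ \emph{special} if $i$ or $i+1$ is a site. There are at most $2k$ special positions, and the walk of $\bfx$ visits each at most once. The other positions form at most $k+1$ intervals, on each of which $\delta$ is constant. If $i_t$ lies in one of these intervals and $j_t-i_t=\delta(i_t)$, then $t$ is not a mismatch. Group the mismatches according to the interval or special position that contains $i_t$. This gives at most $3k+1$ groups of consecutive mismatches, and within each group $S$ omits some value of $\{-k,\ldots,k\}$.

Let $\rho_0=0$, and for $a\geq1$ let $\rho_a$ be the first index after $\rho_{a-1}$ at which $S$ equals $(-1)^ak$. For $a\geq2$, the walk $S$ takes every value of $\{-k,\ldots,k\}$ between the indices $\rho_{a-1}$ and $\rho_a$. If all these indices belong to mismatches, the group must change between them. The group changes at most $3k$ times, so the number of mismatches is at most $\rho_{3k+2}$.

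By symmetry and the strong Markov property, $\rho_{3k+2}$ is distributed as the first time at which $S$ reaches $A=k+2k(3k+1)\leq9k^2$. By the reflection principle, this time exceeds $T$ with probability at most
\[
\Pr\big[|S_T|\leq A\big]=O\big(A/\sqrt T\big).
\]
For $T=C_0k^4$ with a sufficiently large constant $C_0$, this is at most $0.01$.
\end{IEEEproof}

\end{document}
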